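\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setenumerate{label=\textup{(\roman*)},noitemsep}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{problem*}{Open problem}

\newenvironment{proofclaim}
  {\par\noindent{\it Proof of Claim~\theclaim}. }{\strut\hfill$\lozenge$\par\medskip}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\DeclareMathOperator{\Ball}{Ball}
\let\leq\leqslant
\let\geq\geqslant
\let\epsilon\varepsilon

\title{The cop number of $K_t$-minor-free graphs is subquadratic}
\author{Claude}
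\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{cop number} of a connected graph is the least number of cops that can capture a robber in the usual pursuit game on the graph.
Andreae showed in 1986 that connected $K_t$-minor-free graphs have cop number $\Oh(t^2)$.
We prove that they have cop number $o(t^2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite connected graph.
In the game of \emph{Cops and Robber} on $G$, several cops choose their starting vertices, and then a robber chooses his.
In each round, first every cop and then the robber either stays in place or moves to a neighbor.
All positions are visible, and the robber is \emph{captured} when he shares a vertex with a cop.
The \emph{cop number} $c(G)$, defined by Aigner and Fromme~\cite{AF84}, is the least number of cops that can force a capture.
Our main result is the following.

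\begin{thm}\label{thm:main}
For every $\epsilon>0$, there exists an integer $t_0$ such that for every integer $t\geq t_0$ and every connected $K_t$-minor-free graph $G$,
\[
c(G)\leq \epsilon t^2.
\]
\end{thm}

Andreae~\cite{And86} proved that $c(G)\leq\binom{t-1}{2}$ for these graphs.
Kenter, Meger, and Turcotte~\cite{KMT} refined his method and obtained substantial gains when the excluded minor is small or sparse, but for $K_t$ their bound is still $(\frac12-o(1))t^2$.
Bollob\'as, Kun, and Leader~\cite[Question~2]{BKL} asked how large the cop number of a $K_t$-minor-free graph can be.
Theorem~\ref{thm:main} shows that the answer is not quadratic.
To our knowledge, it is the first improvement of the leading term of Andreae's bound.
In the other direction, the incidence graph of a projective plane of order $n$ has cop number at least $n+1$ and has $\Oh(n^3)$ edges, which gives a lower bound in $\Omega(t^{2/3})$.

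The question is closely tied to two conjectures.
The first, due to Meyniel, states that connected $n$-vertex graphs have cop number $\Oh(\sqrt n)$.
After the bound $n/2^{(1-o(1))\sqrt{\log_2 n}}$ of Lu and Peng~\cite{LP12} and of Scott and Sudakov~\cite{SS11}, Erde~\cite{Erde26} recently proved the bound $\Oh(n^{3/4}\log n)$; he reports that Geneson independently obtained essentially the same result.
Bose, Esperet, Hodor, Joret, Micek, and Rambaud~\cite{BEHJMR} proved a bound that is sublinear in the vertex cover number.
These results do not apply to our problem, since neither parameter is bounded in terms of $t$.

The second, due to Schr\"oder~\cite{Sch01}, states that connected graphs of orientable genus $g$ have cop number at most $g+3$.
Mohar~\cite{Moh17} conjectured that the truth is $g^{1/2+o(1)}$.
Bowler, Erde, Lehner, and Pitz~\cite{BELP} proved the upper bound $\frac43g+\frac{10}3$, and Erde and Lehner~\cite{EL21} announced that the coefficient can be lowered to about $1.268$.
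By Euler's formula, a graph of Euler genus $g$ is $K_t$-minor-free for some $t=\Oh(\sqrt{g+1})$.
Thus, Theorem~\ref{thm:main} has the following consequence.

\begin{cor}
Connected graphs of Euler genus at most $g$ have cop number $o(g)$.
In particular, Schr\"oder's conjecture holds for all sufficiently large $g$.
\end{cor}

Andreae's strategy builds a model of a complete graph from shortest paths and spends one cop on each of its edges.
We build the model from paths that can be guarded in bulk, at an average cost of $o(1)$ cops per path.
A central step is to look at the least radius at which large clique models appear.
Below this radius, trees can be guarded very cheaply, and this allows few cops to drive the robber away from a model of least radius and to take control of it.
Section~\ref{sec:outline} describes the argument in more detail.
It does not use the graph minor structure theorem.

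The saving over $t^2$ given by our proof grows very slowly, and we make no attempt to quantify it.
The following remains open.

\begin{problem*}
Is there $\delta>0$ such that connected $K_t$-minor-free graphs have cop number $\Oh(t^{2-\delta})$?
\end{problem*}

\section{Outline}\label{sec:outline}

We use $[n]$ for $\{1,\dots,n\}$, and we often identify a path or a tree with its vertex set.
A set of vertices is \emph{connected} if it is nonempty and induces a connected subgraph.
Two disjoint sets are \emph{adjacent} if some edge has an end in each.
A \emph{model} of a graph $H$ consists of disjoint connected \emph{branch sets}, one for each vertex of $H$, such that adjacent vertices have adjacent branch sets.

Replacing all edges of a graph by paths of equal length does not decrease the cop number~\cite{BI93}, and for $t\geq4$ it creates no $K_t$-minor.
Hence, throughout the paper, $G$ is a connected $K_t$-minor-free graph with no cycle of length less than $1000$.
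Let $\Ball(z,r)$ be the set of vertices at distance at most $r$ from $z$ in $G$.
For disjoint $U,X\subseteq V(G)$ and $u\in U$, let $d_U(u,X)$ be the least length of a path from $u$ to $X$ with all vertices but the last in $U$.
The cops always move in the whole of $G$, whereas $d_U$ measures distances for a robber who is confined to $U$.

A path $P=v_0\dots v_\ell$ is a \emph{fence} for a set $U$ if it is a shortest path between its ends in $G[U\cup P]$.
Then every subpath of $P$ is a fence for every subset of $U$.
The \emph{shadow} of $u\in U\cup P$ is $v_{\min\{d,\ell\}}$, where $d$ is the distance from $v_0$ to $u$ in $G[U\cup P]$.
Each vertex of $P$ is its own shadow, and adjacent vertices have equal or adjacent shadows.
So, as in~\cite{AF84}, if the robber stays in $U\cup P$, then a cop on $P$ reaches the robber's shadow within $\ell+1$ rounds and can follow it from then on.
This cop captures the robber if he ever steps on $P$.

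Let $U$ and $X$ be disjoint.
A team of cops \emph{guards $X$ from $U$} if it follows a strategy with the following property: if the robber stays in $U$ during some bounded setup period, and the first vertex outside $U$ that he visits is in $X$, then he is captured by the next round.
One cop can guard from $U$ a fence for $U$ that is disjoint from $U$, and no cop is needed for a set that is not adjacent to $U$.

Suppose that the robber stays in a set $R$.
A team \emph{holds} him in a connected set $U\subseteq R$ if he is in $U$ and the team has completed the setup of a guard of $R-U$ from $U$.
We then call $U$ the \emph{territory}.
To \emph{delete} a fence $P$ for the territory $U$ means to send a new cop to the shadow on $P$, and then to replace $U$ by the component of $U-P$ containing the robber.
Every statement that the cops can achieve something includes the alternative that they capture the robber.

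Let $W$ be a connected set and let $w\in[t]$.
A \emph{$w$-state} in $W$ is a pair $(R,\calB)$, where $R\subseteq W$ is connected and $\calB$ is a family of at most $2t^2/w$ disjoint connected subsets of $W-R$, each of which is a union of at most $w+2$ fences for $R$.
The following form of Andreae's argument is proved in Section~\ref{sec:prelim}.

\begin{lemma}\label{lem:reduction}
Suppose that for every $w$-state $(R,\calB)$ in $W$, against a robber who stays in $R$, $s$ cops can hold him in a territory $U\subseteq R$ while guarding $\bigcup\calB$ from $U$.
Then $2s+w+2$ cops can capture a robber who stays in $W$.
\end{lemma}

Most of the paper is devoted to the next statement.

\begin{lemma}\label{lem:key}
There is an absolute constant $c_0$ such that the following holds for every $\epsilon\in(0,1)$ and every sufficiently large $t$.
Let $R_*$ be a connected set, and let $\calT$ be a family of at most $2t^{1.4}$ disjoint connected subsets of $V(G)-R_*$.
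Against a robber who stays in $R_*$, at most $c_0\epsilon t^2$ cops can hold him in a territory adjacent to fewer than $\epsilon t^{1.4}$ members of $\calT$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w=\lceil t^{0.6}\rceil$, and let $(R,\calB)$ be a $w$-state in $V(G)$.
Apply Lemma~\ref{lem:key} with $R_*=R$ and $\calT=\calB$.
The members of $\calB$ adjacent to the resulting territory consist of at most $\epsilon t^{1.4}(w+2)\leq2\epsilon t^2$ fences, and we guard each of these with one more cop.
By Lemma~\ref{lem:reduction}, $c(G)\leq 2(c_0+2)\epsilon t^2+w+2$ for all large $t$.
Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

We now explain how Lemma~\ref{lem:key} is proved.
Call the members of $\calT$ \emph{terminals}.
The cops keep deleting fences, and use them to create new adjacencies between terminals in a minor of $G$.
After a cheap preparation, more than $Ct^2$ such adjacencies would give a $K_t$-minor, where $C$ depends only on $\epsilon$ (Lemma~\ref{lem:terminals}).
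So the process stops, and it can only stop because few terminals are adjacent to the territory.
The task is to pay only $\Oh(\epsilon/C)$ cops per adjacency.

The saving comes from the fact that a fence needs no cop while the robber is far from it.
Suppose that many fences lie in a ball of radius $r$, and that the robber, who cannot cross them, is always within distance $3r$ of only a few.
Then a few cops waiting at the center can guard them all (Lemma~\ref{lem:stations}).

The adjacencies come from models of $K_q$, for a large constant $q$, that are well connected to the terminals.
We always take such a model of least radius $\sigma$.
By minimality, every tree made of $m$ shortest paths of length well below $\sigma$ can be guarded with $m^{1-\Omega(1/q)}$ cops (Lemma~\ref{lem:broom}).
By deleting such trees, $o(t^2)$ cops can ensure that the robber is never close to many members of a given family of sets, even if ``close'' means a large multiple of $\sigma$ (Lemma~\ref{lem:scatter}).
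This lets them drive him away from the model and occupy it in his absence (Lemma~\ref{lem:occupy}).

After occupying models with about $\epsilon t^2$ fences in total, we must free most of the cops involved.
Consider the graph recording which models are close to each other.
Where this graph expands, the models share cops by Hall's theorem.
The rest of the graph falls into small parts that are far apart.
In each part, we delete short paths between fences until the robber is never close to many fences of one model.
This ends quickly, up to few exceptions, since otherwise the new paths would give a $K_t$-minor.

\section{Preliminaries}\label{sec:prelim}

We use the following classical results.
Every $K_t$-minor-free graph has average degree $\Oh(t\sqrt{\log t})$, by Kostochka~\cite{Kos84} and Thomason~\cite{Tho84}.
For fixed $q$, every $n$-vertex graph with no $K_{q,q}$ subgraph has $\Oh(n^{2-1/q})$ edges~\cite{KST54}.
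In a digraph with a fixed set of sources, the sets of final vertices of families of disjoint paths starting at sources are the independent sets of a matroid~\cite{Per68}.

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Obtain $H$ from $K_t$ by replacing each vertex by a path on $\lceil t/w\rceil$ vertices, each of which receives at most $w$ of the original edges.
Then $H$ has at most $2t^2/w$ vertices, has maximum degree at most $w+2$, and is not a minor of $G$.

We maintain a $w$-state $(R,\calB)$ such that $\calB$ is a model of an induced subgraph $H[S]$, every member of $\calB$ is adjacent to $R$, and $\bigcup\calB$ contains all neighbors of $R$ in $W-R$.
Moreover, a team of $s$ cops holds the robber, who stays in $W$, in a subset of $R$.
Initially, $R=W$ and $\calB=\emptyset$.

Choose $v\in V(H)-S$ and $u\in R$.
For each neighbor of $v$ in $S$, take a shortest path in $G[R]$ from $u$ to a neighbor of its branch set.
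Let $B_v$ be the union of $\{u\}$ and these paths, and delete it with the $w+2$ spare cops.
Let $R'$ be the component of $R-B_v$ containing the robber, and let $\calB'$ consist of the members of $\calB\cup\{B_v\}$ adjacent to $R'$.
The robber now stays in $R'$, so a second team of $s$ cops can apply the hypothesis to $(R',\calB')$.
Afterwards, this team holds the robber by itself, and all other cops are free.
The invariants are restored and $|R'|<|R|$, so the process ends with a capture.
\end{proof}

In the next lemma, a \emph{station} is a vertex of $G$, and a vertex may be listed as a station several times.

\begin{lemma}\label{lem:stations}
Let $r$ be a positive integer, let $\calP$ be a family of fences for $U$ that are disjoint from $U$, and consider a list of $s$ stations.
Suppose that for every $u\in U$, the fences $P\in\calP$ with $d_U(u,P)\leq3r$ can be assigned to distinct stations $z_P$ of the list so that $P\subseteq\Ball(z_P,r)$.
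Then $8s$ cops can guard $\bigcup\calP$ from $U$.
\end{lemma}

\begin{proof}
Form four shifts, each with two cops at every station.
The shifts start in turn, one every $r$ rounds.
Consider a shift that starts in round $0$, when the robber is at $u$, and a fence $P=v_0\dots v_\ell$ with $d_U(u,P)\leq 3r$.
Let $v_i$ be the shadow of $u$.
In rounds $0,\dots,r-1$, the two cops from $z_P$ go to $v_{\max\{i-r,0\}}$ and $v_{\min\{i+r,\ell\}}$.
The shadow is now between them.
They walk towards it along $P$, and one of them steps on it by round $2r-1$.
He follows it, so the robber is captured if he steps on $P$ in one of the rounds $2r,\dots,3r-1$.
Otherwise, both cops return to $z_P$ in rounds $3r,\dots,4r-1$.
A fence with $d_U(u,P)>3r$ cannot be reached by round $3r-1$.
Hence, after the first $2r$ rounds, every round is covered by some shift.
\end{proof}

A \emph{separation} of a graph $J$ is a pair $(A,B)$ with $A\cup B=V(J)$ and no edge between $A-B$ and $B-A$.
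Its \emph{order} is $|A\cap B|$.
The next lemma is a variant of a result of Robertson and Seymour~\cite{GM13}, and we follow their argument.

\begin{lemma}\label{lem:rooted}
Let $J$ be a graph, let $Z\subseteq V(J)$ be nonempty, and let $p$ be a positive integer.
Let $B_1,\dots,B_\ell$ be disjoint nonempty subsets of $V(J)$ with $\ell\geq2|Z|$, such that
\begin{enumerate}
\item each $B_i$ is connected, or all its components meet $Z$;
\item any two of the sets are adjacent, or both meet $Z$;
\item every separation $(A,B)$ with $Z\subseteq A$ and $B_i\subseteq B-A$ for some $i$ has order at least $p$.
\end{enumerate}
Then $J$ has a model of $K_p$ in which every branch set meets $Z$.
\end{lemma}

\begin{proof}
We use induction on $|V(J)|+|E(J)|$.
The separation $(Z,V(J))$ shows that $|Z|\geq p$.
Removing an edge with both ends in $Z$ preserves the hypotheses, so assume that there is no such edge.

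Suppose that a separation as in (iii) has order exactly $p$ and $A-B\neq\emptyset$.
Every $B_j$ meets $B$ by (ii).
The hypotheses hold for $J[B]$, the set $A\cap B$, and the sets $B_j\cap B$, so $J[B]$ has a model of $K_p$ with one vertex of $A\cap B$ in each branch set.
By (iii) and Menger's theorem, $J[A]$ has $p$ disjoint paths from $Z$ to $A\cap B$, and these complete the model.
So assume that there is no such separation.

Suppose that an edge $e$ does not join two distinct sets $B_i$, and contract it.
This preserves (i) and (ii).
If (iii) fails, then $J$ has a separation $(A,B)$ as in (iii), of order $p$, with both ends of $e$ in $A\cap B$.
Then $A-B=\emptyset$, so $Z=A\cap B$ contains both ends of $e$, a contradiction.
Hence, induction applies.

In the remaining case, each $B_i$ is a subset of $Z$ or a single vertex outside $Z$.
The latter vertices form a clique $Q$ with $|Q|\geq\ell-|Z|\geq p$, and all vertices outside $Z\cup Q$ are isolated.
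By (iii), no set of fewer than $p$ vertices covers all edges between $Z$ and $Q$.
By K\H{o}nig's theorem, $p$ of these edges form a matching, which is the required model.
\end{proof}

The last tool is built from two applications of a concentrator, in the sense of Pinsker~\cite{Pin73}.

\begin{lemma}\label{lem:flexible}
For every $\beta>0$, there is $\delta>0$ such that for every sufficiently large $p$, there is a list of subsets of $[p]$, of total size at most $\beta p^2$, with the following property.
The edges of every graph on $[p]$ with maximum degree at most $\delta p$ can be assigned to distinct entries of the list so that each edge is contained in its entry.
\end{lemma}

\begin{proof}
Let $a=\lceil12/\beta\rceil$, $Q=[\lfloor p/a\rfloor]$, and $\delta_0=1/(200a^3)$.
Fix a map from $[p]$ to $Q$ with fibers of size at most $2a$, and compose it with three independent random permutations of $[p]$ to get $f_1,f_2,f_3$.
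For $1\leq i\leq\delta_0p$, the probability that all three maps send some $i$-set into a common $i$-set is at most
\[
(ep/i)^{2i}(2ai/p)^{3i}=(8e^2a^3i/p)^i\leq3^{-i}.
\]
Fix maps for which this happens for no such $i$, and let $N(y)=\bigcup_{j} f_j^{-1}(y)$ for $y\in Q$.
Then $|N(y)|\leq6a$.
By Hall's theorem, any set of at most $\delta_0p$ elements $v$ can be matched to distinct elements $y\in Q$ with $v\in N(y)$.

The list consists of the sets $N(y)\cup N(y')$ for $(y,y')\in Q^2$, and has total size at most $12p^2/a$.
Let $\delta=\delta_0/(6a)$, and orient the given graph arbitrarily.
For each $u$, match its out-neighbors $v$ to distinct elements $y(u,v)$ as above.
For each $y$, at most $6a\delta p$ vertices $u$ have $y(u,v)=y$ for some $v$; match them to distinct elements $y'(u,y)$.
Assign the arc $uv$ to the pair $(y,y'(u,y))$ with $y=y(u,v)$.
This pair determines $u$, and then $v$.
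\end{proof}

\section{From dense minors to complete minors}\label{sec:dense}

From now on, fix $\epsilon$, $R_*$, and $\calT$ as in Lemma~\ref{lem:key}, and let
\[
k=\epsilon t^2,\qquad \tau=\epsilon t^{1.4},\qquad M=t^2\log^7t.
\]
We assume that $t$ is large in terms of $\epsilon$ and of all constants derived from it.
Constants in $\Oh(\cdot)$ are absolute, and those in $\Oh_\epsilon(\cdot)$ may depend on $\epsilon$.
A connected subset of $R_*$ is \emph{poor} if it is adjacent to fewer than $\tau$ terminals.

To \emph{join} sets $X_1,\dots,X_j$ that are disjoint from the territory $U$, we choose $u\in U$ and, for each $X_i$ adjacent to $U$, delete a shortest path in $G[U]$ from $u$ to a neighbor of $X_i$.
This takes at most $j$ cops.
The union of the paths is called a \emph{connector}.
It is adjacent to every $X_i$ that is adjacent to $U$ or to a later territory.
Distinct connectors are disjoint.

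Let $\calZ$ be a family of disjoint connected sets, all disjoint from $U$.
A graph $F$ on $\calZ$ is \emph{realized in $U$} if there are disjoint connected sets $A'$ for $A\in\calZ$, with $A\subseteq A'\subseteq A\cup U$, that form a model of $F$.
We say that $\calZ$ is \emph{$s$-sparse} for $U$ if every graph with maximum degree at most $t$ that is realized in $U$ has at most $s$ edges.
This property passes to subfamilies of $\calZ$ and subsets of $U$.
In this section, we give two ways to make a family sparse.

\begin{lemma}\label{lem:terminals}
There is $C\geq2$, depending only on $\epsilon$, such that at most $2k$ cops can hold the robber in a territory $R_0\subseteq R_*$ with the following property.
Either $R_0$ is poor, or some family of terminals is $Ct^2$-sparse for $R_0$ and contains all but at most $\tau/4$ of the terminals adjacent to $R_0$.
\end{lemma}

\begin{proof}
Split the terminals into $p=\lceil20t/\epsilon\rceil$ possibly empty groups of size at most $\tau/(8t)$.
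Apply Lemma~\ref{lem:flexible} to the set of groups with $\beta=\epsilon^3/500$, so that $\beta p^2\leq k$, and let $C=\max\{2,32/\delta\}$.
Also split the terminals, and separately the groups, into as few \emph{blocks} of size at most $\lceil\sqrt t\rceil$ as possible.
Let $\mu=\lceil\log t\rceil$.
The cops perform the following joins, where in (ii) and (iii) a group stands for the union of its terminals.
\begin{enumerate}
\item For each group, join its terminals.
\item For each entry of the list from Lemma~\ref{lem:flexible}, join its groups.
\item For each block of terminals and each block of groups, join all the members of the two blocks, and do so $\mu$ times.
\end{enumerate}
This takes $k+\Oh_\epsilon(t^{1.9}\log t)\leq2k$ cops.
Let $R_0$ be the resulting territory, and assume that it is not poor.

At least $8t$ groups contain a terminal adjacent to $R_0$.
Choose $2t$ of them and call them \emph{colors}.
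The \emph{center} of a color is the union of its connector from (i) and its terminals adjacent to that connector.
It is connected, and it is adjacent to every connector from (ii) or (iii) made for this group.
Let $\calZ$ be the family of terminals that are adjacent to $R_0$ and belong to no color.
At most $\tau/4$ terminals belong to colors.

Suppose that a graph $F$ on $\calZ$ with maximum degree at most $t$ and $f>Ct^2$ edges is realized in $R_0$.
Give each member of $\calZ$ a uniformly random color, independently.
For distinct colors $x,y$, let $X$ count the ordered pairs of adjacent vertices of $F$ with colors $(x,y)$.
Its mean is $\lambda=f/(2t^2)\geq C/2$.
Two distinct ordered pairs are positively correlated only if they have the same first or the same second vertex, so
\[
\operatorname{Var}X\leq\lambda+2f\cdot2t\cdot(2t)^{-3}=2\lambda.
\]
By Chebyshev's inequality, the pair $xy$ is \emph{missing}, meaning that $X=0$, with probability at most $4/C$.
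Hence, with probability at least $1/2$, at most $16t^2/C$ pairs are missing.

For a block of terminals and a block of groups, the number of terminals of the first that get a color in the second is a sum of independent indicators, with mean at most $1$.
It exceeds $\mu$ with probability at most $1/\mu!=t^{-\omega(1)}$.
So we can fix a coloring with at most $16t^2/C$ missing pairs in which this number is always at most $\mu$.
Then each member of $\calZ$ can be attached to the center of its color by its own connector from (iii).
This gives $2t$ disjoint connected sets, one per color, that are pairwise adjacent except for the missing pairs.
Some $t$ colors are each in at most $32t/C\leq\delta p$ missing pairs.
By Lemma~\ref{lem:flexible}, each missing pair among them can be repaired by its own connector from (ii).
We obtain a model of $K_t$, a contradiction.
\end{proof}

The second lemma allows many more sets and loses a polylogarithmic factor.
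It uses random routing in a hypercube, as in Valiant and Brebner~\cite{VB81}.

\begin{lemma}\label{lem:seeds}
Let $U$ be connected, and consider $n\leq t^2$ disjoint connected sets outside $U$, called \emph{seeds}.
Against a robber who stays in $U$, $\Oh(n\log^3t)$ cops can hold him in a territory $U'\subseteq U$ such that some family $\calZ$ of seeds is $M$-sparse for $U'$ and contains all but $\Oh(n/\log t+t\log t)$ of the seeds adjacent to $U'$.
\end{lemma}

\begin{proof}
Let $N=2^h$ satisfy $t\log t\leq N<2t\log t$.
A seed is \emph{alive} while it is adjacent to the territory.
The cops make a series of attempts.
Suppose that $n'$ seeds are alive at the start of an attempt.
If $n'<N$, then we stop with $\calZ=\emptyset$.
Otherwise, arrange all but fewer than $N$ of them into \emph{cubes} of $N$ seeds, and label the seeds of each cube bijectively by $\{0,1\}^h$.
Join every two seeds of a cube whose labels differ in one coordinate.
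For each label, join all seeds with this label.
If more than a $1/h^2$ fraction of the arranged seeds are no longer alive, then make a new attempt.

An attempt takes at most $(h+1)n'$ cops, and a failed one reduces $n'$ by a factor of at least $1-1/(2h^2)$.
So $\Oh(nh^3)$ cops suffice.
Consider the last attempt, and let $U'$ be the final territory.

The \emph{route} from an arranged seed $A$ to a label $y$ is the sequence $A_0,\dots,A_h$ in the cube of $A$, where the label of $A_i$ agrees with $y$ in the first $i$ coordinates and with the label of $A$ in the others.
For each $i$, every arranged seed is the term $A_i$ of exactly $N$ routes.
A route is \emph{intact} if all its seeds are alive.
At most $(h+1)Nn/h^2$ routes are not intact.
Let $\calZ$ consist of the arranged seeds from which at least $N/2$ routes are intact.
It omits $\Oh(n/h)$ arranged seeds.

Suppose that a graph $F$ on $\calZ$ with maximum degree at most $t$ and $f>M$ edges is realized in $U'$.
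Define $p>0$ by $p^2f=N^2/100$, so that $p=\Oh(h^{-5/2})$.
Independently for each $A\in\calZ$, choose a uniformly random intact route $P_A$ from $A$, call its target the \emph{color} of $A$, and, independently of this, \emph{select} $A$ with probability $p$.
Each color has probability at most $2/N$, and every seed $B$ satisfies
\begin{equation}\label{eq:load}
\sum_{A\in\calZ}\Pr[B\in P_A]\leq2(h+1).
\end{equation}
Call an edge $AB$ of $F$ \emph{good} if $A$ and $B$ are selected and have distinct colors, $P_A$ and $P_B$ are disjoint, and the route of no other selected seed meets $P_A$ or $P_B$.
By~\eqref{eq:load}, the expected number of edges whose two routes meet is at most $2n(h+1)^2=o(f)$.
The expected number whose ends have the same color is at most $2f/N$.
Given $P_A$ and $P_B$, the route of another selected seed meets them with probability at most $4(h+1)^2p=o(1)$.
So the expected number of good edges is $(1-o(1))p^2f$.

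Now count the pairs of edges that have all their ends selected and have the same pair of distinct colors.
Treating disjoint and incident edges separately, their expected number is at most
\[
\frac{f^2}{2}\,p^4\cdot2\Big(\frac2N\Big)^2+ft\,p^3\cdot\frac2N=\Big(\frac1{25}+o(1)\Big)p^2f.
\]
Hence, in some outcome, the good edges give at least $p^2f/2=N^2/200$ distinct pairs of colors.
Attach each end of a good edge to the connector of its color, using the seeds and connectors along its route.
We obtain a minor of $G$ with at most $N$ vertices and at least $N^2/200$ edges.
As $N\geq t\log t$, this contradicts the theorem of Kostochka and Thomason.
\end{proof}

\section{Occupying a clique model of least radius}\label{sec:clique}

The cops start by applying Lemma~\ref{lem:terminals}.
We may assume that $R_0$ is not poor, and we call the terminals of the $Ct^2$-sparse family \emph{free}.
Let
\[
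K=\lceil C/\epsilon\rceil,\qquad D=4K\cdot2^{K^2},\qquad q=24KD.
\]

In this section, $R\subseteq R_0$ is a connected set in which the robber is already held by other cops.
He is \emph{cut off} if cops occupy a set $Y\subseteq R$ of fewer than $q$ vertices and he is in a poor component of $R-Y$.
This achieves the goal of Lemma~\ref{lem:key}, so we treat it like a capture, and leave it implicit in the statements below.

A \emph{clique model} in $R$ is a model $(B_1,\dots,B_q)$ of $K_q$ in $G[R]$ with a \emph{root} $z_i\in B_i$ for each $i$.
Its \emph{radius} is the largest distance in $G[B_i]$ from $z_i$ to a vertex of $B_i$, over all $i$.
A set of terminals is \emph{linked} to the model if $G[R]$ contains disjoint paths, one for each of these terminals, from a root to a neighbor of that terminal.
The model is \emph{anchored} if for every set of at most $\tau/2$ terminals, some set of $q/2$ other terminals is linked to it.
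For a positive integer $\eta$, we say that $R$ is \emph{$\eta$-plain} if it has no anchored clique model of radius at most $40\eta$.
This property passes to connected subsets of $R$.

If a clique model is not anchored, then by Menger's theorem there is a set $Y\subseteq R$ with $|Y|<q/2$ such that each component of $R-Y$ containing a root is adjacent to at most $\tau/2+q/2<\tau$ terminals.
Some branch set avoids $Y$, and therefore
\begin{equation}\label{eq:cut}
\text{some branch set lies in a poor component of $R-Y$.}
\end{equation}

An \emph{$(m,\eta)$-broom} for $U$ is a tree that is a union of at most $m$ fences for $U$, each of length at most $2\eta$, starting at a common vertex.
Given such paths in some order, the $i$th \emph{leg} is the part of the $i$th path that lies on no earlier path.
The nonempty legs are fences and partition the tree.
We use the same term for other trees formed by paths from a common vertex.

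\begin{lemma}\label{lem:broom}
Let $R$ be $\eta$-plain, let $U\subseteq R$ be connected, and let $S\subseteq R$ be an $(m,\eta)$-broom for $U$.
Against a robber who stays in $U$, $\Oh_\epsilon(m)$ cops can reach a position in which $\Oh_\epsilon(m^{1-1/(4q)})$ of them hold him in a subset of $U-S$.
\end{lemma}

\begin{proof}
Let $z$ be the common vertex of the paths of $S$, and let $b=\lceil m^{1/2-1/(8q)}\rceil$.
Delete the legs of $S$.
Below, $V$ denotes the current territory.
To \emph{grow a tree} from $v\in V$ to some sets means to take a breadth-first search tree of $G[V]$ rooted at $v$, and to delete its paths from $v$ to a closest neighbor of each set.

In the first stage, while some $v\in V$ has $d_V(v,P)\leq6\eta$ for $b$ unused legs $P$ of $S$, we grow a tree from $v$ to these legs and declare them used.
The union of the tree and these legs is a \emph{cluster}.
There are at most $m/b$ clusters, and they are disjoint.
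Each consists of at most $2b$ disjoint fences, lies in $\Ball(z,8\eta)$, and induces a subgraph of diameter at most $16\eta$.

In the second stage, while some $v\in V$ has $d_V(v,P)\leq24\eta$ for $b$ unmarked fences $P$ from distinct clusters, we grow a tree from $v$ to these fences and mark them.
This creates at most $2m/b$ trees.

At the end, every $v\in V$ is within $d_V$-distance $6\eta$ of fewer than $b$ unused legs of $S$, and within $d_V$-distance $24\eta$ of at most $2b^2$ unmarked fences of clusters.
Apply Lemma~\ref{lem:stations} with stations at $z$, once with $r=2\eta$ and once with $r=8\eta$.
It shows that $\Oh(b^2)$ cops can guard all these fences from $V$.

It remains to deal with the marked fences and the trees of the second stage.
Let $\Gamma$ be the bipartite graph whose vertices are the clusters and these trees, where each marked fence gives an edge between its cluster and the tree grown to it.
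Then $\Gamma$ is simple and has at most $3m/b$ vertices.
Associate with each edge its marked fence and the corresponding leg of the tree.
The sets associated with distinct edges are disjoint, and they cover all that remains.

Suppose that $\Gamma$ contains $K_{q,q}$.
Pair its clusters with its trees, and root the union of each pair at the vertex from which the tree was grown.
This is a clique model in $R$ of radius at most $24\eta+16\eta$, so it is not anchored.
By~\eqref{eq:cut}, there is a set $Y$ of fewer than $q$ vertices such that some vertex $X$ of this $K_{q,q}$ lies in a poor component $Q$ of $R-Y$.
Place cops on $Y$.
Unless the robber is cut off, the new territory is not adjacent to $Q$.
For every edge of $\Gamma$ at $X$, the associated set either meets $Y$ or lies in $Q$, since its union with $X$ is connected.
Hence, the edges at $X$ need at most $2q$ cops.
Remove $X$ from $\Gamma$, and repeat until no $K_{q,q}$ is left.

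The removals take $\Oh_\epsilon(m/b)$ cops.
By~\cite{KST54}, the number of remaining edges is $\Oh_\epsilon((m/b)^{2-1/q})$, and each needs two cops.
All of $b^2$, $m/b$, and $(m/b)^{2-1/q}$ are $\Oh(m^{1-1/(4q)})$.
Once these guards are set up, we release the $\Oh(m)$ cops used for the deletions.
\end{proof}

The next lemma does not involve the game.
Its induction on the radius is modeled on proofs of quasi-wideness for minor-closed classes~\cite{ADK06}, and the way it removes trees resembles the closure lemma of Drange et al.~\cite{Dra16}.

\begin{lemma}\label{lem:script}
Fix a positive integer $L$, and let $m=\lceil t^{\gamma}\rceil$ with $\gamma=5^{-L-2}$.
Let $\eta$ be a positive integer, and let $\calZ$ be $M$-sparse for $U$.
There are disjoint trees $S_1,\dots,S_a\subseteq U$ with $a\leq2LM/m$, and $\calZ'\subseteq\calZ$ with $|\calZ-\calZ'|\leq18LM/m$, such that
\begin{enumerate}
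\item each $S_j$ is an $(m,\eta)$-broom for $U-(S_1\cup\dots\cup S_{j-1})$;
\item for $U'=U-(S_1\cup\dots\cup S_a)$, every $u\in U'$ has $d_{U'}(u,A)\leq L\eta$ for at most $\sqrt t$ sets $A\in\calZ'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_0=1$ and $s_{i+1}=(s_im)^4$, so that $s_L\leq m^{4^{L+1}}\leq\sqrt t$.
Starting from $U_0=U$ and $\calZ_0=\calZ$, we construct $U_i$ and $\calZ_i$ such that every $u\in U_i$ has $d_{U_i}(u,A)\leq i\eta$ for at most $s_i$ sets $A\in\calZ_i$.
This is trivial for $i=0$.
Each step removes at most $2M/m$ brooms and discards at most $18M/m$ sets.
Fix $i<L$, and write $\rho=i\eta$, $s=s_i$, and $d=d_{U_i}$.
Let $\Delta=s^2m$ and $\Delta'=(\Delta+1)m$.
Note that $(\Delta'+m)(\Delta+1)\leq s_{i+1}\leq t$.

Given $\calY\subseteq\calZ_i$ and a number $\rho'$, assign each vertex of $U_i$ at $d$-distance at most $\rho'$ from $\bigcup\calY$ to a closest member of $\calY$, breaking ties by a fixed order.
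The \emph{$\rho'$-cell} of $A\in\calY$ consists of $A$ and the vertices assigned to it.
Cells are disjoint and connected.

Call two members of $\calZ_i$ \emph{close} if some $v\in U_i$ is within $d$-distance $\rho$ of both.
Let $F$ be an edge-maximal graph of close pairs with maximum degree at most $\Delta$.
We bound $|E(F)|$ by the sampling method of Clarkson and Shor~\cite{CS89}.
Put each member of $\calZ_i$ in $\calY$ independently with probability $1/(2s)$.
Consider an edge $AB$ of $F$ with witness $v$.
With probability at least $1/(8s^2)$, the members of $\calY$ within distance $\rho$ of $v$ are exactly $A$ and $B$.
Then the shortest paths from $v$ to $A$ and to $B$ lie in the union of the $\rho$-cells of $A$ and $B$, so these cells are adjacent.
By sparsity, $|E(F)|\leq8s^2M$.
Discard the at most $16M/m$ sets of degree $\Delta$ in $F$.
By maximality, each remaining set is close to fewer than $\Delta$ remaining sets.

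From now on, cells are the $(\rho-\eta)$-cells of the remaining sets.
Start with $V=U_i$ and with an edgeless graph $F'$ on the cells.
A vertex $v\in V$ \emph{sees} a cell if some shortest path of $G[V]$, of length less than $2\eta$, starts at $v$, avoids all cells, and ends at a neighbor of that cell.
A cell is \emph{saturated} if its degree in $F'$ is at least $\Delta'$.

Suppose that some $v$ sees $\Delta'+m$ unsaturated cells.
Choose one of them, $X$, and $m-1$ others that are not adjacent to $X$ in $F'$.
The paths witnessing that $v$ sees these $m$ cells can be taken in a breadth-first search tree, rooted at $v$, of $G[V]$ minus the cells.
They form an $(m,\eta)$-broom for $V$.
Remove it from $V$, and add to $F'$ the edges from $X$ to the other $m-1$ cells.
Repeat this as long as possible, and let $U_{i+1}$ be the final set $V$.

Adding each broom to its cell $X$ shows that $F'$ is realized in $U$.
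Its maximum degree is at most $\Delta'+m$, so it has at most $M$ edges.
Thus, at most $M/(m-1)$ brooms were removed, and at most $2M/\Delta'$ cells are saturated.
Discard every set whose cell is saturated, and every remaining set close to such a set.
These are at most $2M/m$ sets.
Let $\calZ_{i+1}$ be what is left.

Let $v\in U_{i+1}$ and $A\in\calZ_{i+1}$ satisfy $d_{U_{i+1}}(v,A)\leq\rho+\eta$, and let $P$ be a path attaining this distance.
Let $u$ be the first vertex of $P$ in a cell, say in the cell of $B$.
The last vertex of $P$, and every vertex at most $\rho-\eta$ steps before it, lies in a cell.
So $u$ is at most $2\eta$ steps from $v$, and $v$ lies in or sees the cell of $B$.
We claim that $A$ is equal or close to $B$.
If $u\in A$, then $A=B$.
Otherwise, $d(u,B)\leq\rho-\eta$.
Follow $P$ from $u$ for $\eta$ steps, or up to its penultimate vertex if this comes first.
The vertex reached is within $d$-distance $\rho$ of both $A$ and $B$, as claimed.

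In particular, the cell of $B$ is not saturated.
So, given $v$, there are at most $\Delta'+m$ choices for $B$, and then at most $\Delta+1$ choices for $A$.
This completes the step.
\end{proof}

\begin{lemma}\label{lem:scatter}
Fix a positive integer $L$.
Let $R$ be $\eta$-plain, let $U\subseteq R$ be connected, and consider at most $2t^2/\log^4t$ disjoint connected seeds outside $U$.
Against a robber who stays in $U$, $o(t^2)$ cops can hold him in a territory $U'\subseteq U$ for which there is a family $\calZ'$ of seeds such that
\begin{enumerate}
\item $\calZ'$ contains all but $\Oh(t^2/\log^5t)$ of the seeds adjacent to $U'$;
\item every $u\in U'$ has $d_{U'}(u,A)\leq L\eta$ for at most $\sqrt t$ seeds $A\in\calZ'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:seeds}, which takes $\Oh(t^2/\log t)$ cops.
Apply Lemma~\ref{lem:script} to the resulting territory and sparse family.
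Then apply Lemma~\ref{lem:broom} to $S_1,\dots,S_a$ in order.
This is possible, since $S_j$ is a broom for the territory at its turn.
The brooms take $a\cdot\Oh_\epsilon(m^{1-1/(4q)})+\Oh_\epsilon(m)$ cops, which is $o(t^2)$ because $m$ is a fixed positive power of $t$.
The final territory avoids all brooms, and distances do not decrease when the territory shrinks.
\end{proof}

\begin{lemma}\label{lem:evict}
Let $R$ be $\eta$-plain, and let $W\subseteq R\cap\Ball(z,1000\eta)$ be connected.
Then $o(t^2)$ cops can force the robber to visit a vertex outside $W$.
\end{lemma}

\begin{proof}
It suffices to verify the hypothesis of Lemma~\ref{lem:reduction} with $w=\lceil\log^4t\rceil$ and $s=o(t^2)$.
Let $(U,\calB)$ be a $w$-state in $W$.
Apply Lemma~\ref{lem:scatter} with $L=3000$ and with the members of $\calB$ as seeds.
The seeds that are adjacent to $U'$ and not in $\calZ'$ consist of $\Oh(t^2/\log t)$ fences, and each of these gets a cop.
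The fences of the seeds in $\calZ'$ are guarded by Lemma~\ref{lem:stations}, with $r=1000\eta$ and $\lceil\sqrt t\rceil(w+2)$ stations at $z$.
\end{proof}

We can now occupy a clique model.
Each of its paths will be a fence only while the robber is kept off all the others, so the paths cannot be deleted one at a time.
Lemma~\ref{lem:evict} gives the cops time to take them all at once.

\begin{lemma}\label{lem:occupy}
Let $F$ be a graph on the free terminals with at most $Ct^2$ edges.
With the temporary help of $o(t^2)$ cops, the robber can be held in a territory $R'\subseteq R$ by placing one cop on each of the following fences for $R'$, all contained in $R-R'$:
\begin{enumerate}
\item at most $4q^2$ disjoint fences contained in $\Ball(z,5\sigma)$, for some vertex $z$ and some integer $\sigma\geq100$ such that $R$ is $\lfloor\sigma/50\rfloor$-plain;
\item $q/2$ further fences.
\end{enumerate}
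Moreover, a complete graph on some $q/6$ free terminals is realized in the union of these fences.
These terminals are pairwise nonadjacent in $F$ and have degree at most $t^{0.7}$ in $F$.
\end{lemma}

\begin{proof}
If $R$ has no anchored clique model, then Lemma~\ref{lem:evict} with $W=R$ and $\eta=|V(G)|$ shows that the robber is captured or cut off.
So take an anchored clique model of least radius $\sigma$, and let $z$ be one of its roots.
Three branch sets contain a cycle of length at most $6\sigma+3$, so $\sigma\geq100$.
Let $\eta=\lfloor\sigma/50\rfloor$.
Then $R$ is $\eta$-plain and $\sigma\leq100\eta$.

Fix an edge between every two branch sets.
Replace each branch set by the union of the paths from its root to the ends of these edges in a breadth-first search tree of the branch set.
Call the roots, these ends, and the vertices of degree at least $3$ in the resulting trees \emph{special}.
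Partition the trees into the special vertices, viewed as one-vertex paths, and the paths that remain after removing them.
This gives at most $4q^2$ disjoint paths, each of length at most $\sigma$.

While one of the paths can be replaced by a shorter path in $G[R]$ with the same ends that avoids all the other paths, make the replacement.
Let $X$ be the union of the final paths.
Each of them is a fence for $R-X$, and $X$ is the union of the branch sets $B_1,\dots,B_q$ of a clique model with the same roots.
Every vertex of $X$ is at distance at most $4\sigma+1$ from $z$ in $G[R]$.

Place a cop on each path.
Apply Lemma~\ref{lem:evict} to the set $W$ of vertices at distance at most $10\sigma$ from $z$ in $G[R]$.
When the robber is outside $W$, he needs more than $5\sigma$ rounds to reach $X$.
Within $\sigma+1$ rounds, every cop reaches the shadow on his path.
So the robber is held in a component of $R-X$.

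We choose a linked set of $q/2$ terminals, one terminal at a time.
At each step, forbid the terminals adjacent to $R_0$ that are not free, the terminals of degree more than $t^{0.7}$ in $F$, and the terminals already chosen together with their neighbors in $F$.
These are at most $\tau/4+2Ct^{1.3}+q(t^{0.7}+1)\leq\tau/2$ terminals.
As the model is anchored, some $q/2$ other terminals form a linked set.
Linked sets are the independent sets of a matroid, so one of these terminals can be added to those already chosen.

Let $Q_1,\dots,Q_{q/2}$ be disjoint paths linking the chosen terminals, numbered so that $Q_i$ starts at the root of $B_i$.
For $i=1,\dots,q/2$, let $P_i$ be a shortest path between the ends of $Q_i$ in
\[
G\big[R-\big((P_1\cup\dots\cup P_{i-1})-Q_i\big)\big].
\]
Then $P_i$ is a fence for $R-(P_1\cup\dots\cup P_{i-1})$, and we delete these paths in order.
A vertex of $P_i$ that lies on an earlier path belongs to $Q_i$.
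Hence, every vertex lies on at most two of the paths $P_i$.

Obtain $J$ from $G[X\cup P_1\cup\dots\cup P_{q/2}]$ by attaching a new vertex $x_i$, which represents the $i$th terminal, to the last vertex of $P_i$.
Let $Z$ be the set of new vertices.
Consider a separation $(A,B)$ of $J$ with $Z\subseteq A$ and some branch set in $B-A$.
Every branch set meets $B$, so each of the $q/2$ connected sets $\{x_i\}\cup P_i\cup B_i$ meets $A\cap B$.
A vertex lies in at most three of them, so $|A\cap B|\geq q/6$.
By Lemma~\ref{lem:rooted}, $J$ has a model of $K_{q/6}$ whose branch sets all meet $Z$.
The vertices of $Z$ have degree $1$, so we may keep exactly one of them in each branch set.
This gives the required complete graph.
\end{proof}

\section{Guarding many clique models}\label{sec:batch}

In this section, we prove Lemma~\ref{lem:key}.
The use of expansion together with Hall's theorem in Claim~\ref{claim:core} follows earlier work on Meyniel's conjecture~\cite{BKL,LP12,SS11}.

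\begin{proof}[Proof of Lemma~\ref{lem:key}]
We keep the notation of Section~\ref{sec:clique}.
The cops stop as soon as the robber is captured or cut off, or the territory is poor.
Until then, they maintain a graph $F$ on the free terminals, with maximum degree at most $t^{0.7}+q$, that is realized in the part of $R_0$ outside the territory.
Initially, $F$ has no edges.
By sparsity, it always has at most $Ct^2\leq Kk$ edges.

We describe a \emph{phase} that adds at least $k/500$ edges to $F$ and uses $\Oh(k)$ new cops, of which only $\Oh(k/K)$ are needed afterwards.
At most $500K$ phases can be completed.
So the cops stop, and they use $\Oh(k)$ cops in total, as required.

A phase starts with $n=\lfloor k/(4q^2)\rfloor$ applications of Lemma~\ref{lem:occupy}.
After each one, we add the complete graph to $F$.
This preserves the properties of $F$, and adds $n\binom{q/6}{2}\geq k/500$ edges.
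The fences from item~(ii) of the lemma number at most $k/K$, and they keep their cops.
The fences from item~(i) of one application form a \emph{bundle}, and its vertex $z$ is the \emph{depot} of the bundle.
The bundles have at most $k$ fences in total, and the rest of the phase serves to release their cops.

Let $\sigma$ be the largest value from these applications, and let $\eta=\lfloor\sigma/50\rfloor$.
The current territory and all later ones are $\eta$-plain.
Let
\[
a=\lceil\log_2K\rceil,\qquad r_j=5\sigma\cdot4^j,\qquad r_*=r_{a+K^2},\qquad r=2(K+1)^2r_*.
\]
Since $\sigma\leq100\eta$, we have $3r\leq L\eta$ for $L=3000(K+1)^24^{a+K^2}$, which depends only on $\epsilon$.

First, we merge the fences of each bundle into disjoint connected \emph{classes}.
Each fence of the bundle is a class of level $0$.
For $j=0,\dots,a-1$ in turn, do the following.
While some vertex of the current territory $V$ is within $d_V$-distance $3r_j$ of two classes of level $j$ of the same bundle, delete a shortest path in $G[V]$ between their neighborhoods.
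The two classes and the path become one class of level $j+1$.
By induction, a class of level $j$ lies within distance $r_j$ of its depot and consists of fewer than $2^{j+1}$ fences, of which $2^j$ are original.
In particular, each bundle now has at most $8q^2$ fences.

For $j<a$, every vertex of the territory $V$ is now within $d_V$-distance $3r_j$ of at most one class of level $j$ of each bundle.
Apply Lemma~\ref{lem:stations} to each bundle and each $j<a$, with radius $r_j$ and $2^{j+1}$ stations at the depot.
This guards all classes of level less than $a$ with $\Oh(Kn)=\Oh(k/K)$ cops.
Call the classes of level $a$ \emph{full}.
There are at most $k/K$ of them, and each has at most $4K$ fences.

Next, we attach the full classes to terminals, one bundle at a time.
For each full class that is adjacent to the current territory, choose a free terminal adjacent to the territory, and join the class and the terminal.
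We make the choices so that
\begin{enumerate}[label=(t\arabic*)]
\item each terminal is chosen at most once per bundle, and at most $t^{0.7}+1$ times in the phase;\label{t1}
\item no pair of terminals is chosen for two different bundles of the phase.\label{t2}
\end{enumerate}
These conditions rule out at most $k/t^{0.7}+16q^4(t^{0.7}+1)=o(\tau)$ terminals at each step.
The territory is not poor, so it is adjacent to at least $3\tau/4$ free terminals, and a choice is always available.

Now split the full classes into as few groups of size at most $\lceil\log^4t\rceil$ as possible, and join the classes of each group.
Each nonempty connector, together with the classes of its group adjacent to it, forms a seed.
The two kinds of joins take at most $3k/K$ cops, who stay.
Apply Lemma~\ref{lem:scatter} to these seeds, and keep its $o(t^2)$ cops.
Let $U$ be the resulting territory.
A full class is \emph{active} if it is adjacent to $U$ and lies in a seed of $\calZ'$.
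Every active class has been attached to a terminal.
The other full classes adjacent to $U$ consist of $\Oh_\epsilon(t^2/\log t)$ fences, which keep their cops.
It remains to guard the active classes.
Since $\sqrt t\lceil\log^4t\rceil\leq t$, we have that
\begin{equation}\label{eq:few}
\text{each $u\in U$ is within $d_U$-distance $3r$ of active classes of at most $t$ bundles.}
\end{equation}

Let $\Lambda$ be the graph on the $n$ bundles in which two bundles are adjacent if their depots are at distance at most $2r_*$ in $G$.
While the remaining graph has a nonempty set $A$ of at most $t^{1.5}$ vertices with at most $|A|/K$ neighbors outside $A$, remove $A$ and these neighbors, and call $A$ a \emph{part}.
Call the final graph the \emph{core}.
There are no edges of $\Lambda$ between distinct parts.
At most $n/K$ bundles are removed as neighbors, and their at most $2k/K$ fences keep their cops.

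\begin{claim}\label{claim:core}
The active classes of the bundles in the core can be guarded from $U$ by $\Oh(k/K)$ cops.
\end{claim}

\begin{proofclaim}
In the core, adding its neighbors to a set of at most $t^{1.5}$ vertices multiplies its size by at least $1+1/K$.
Hence, every component has more than $t^{1.5}$ vertices.
Also, for every set $A$ of at most $t$ vertices, the set $A^+$ of vertices within distance $K^2$ of $A$ in the core satisfies $|A^+|\geq K|A|$.

Take a maximal set of \emph{leaders} at pairwise distance more than $2K$ in the core, and assign each vertex to a closest leader.
Every vertex is within distance $2K$ of its leader, and every leader receives at least $K$ vertices.
If a leader receives $s$ vertices, then put $8q^2\lceil s/K\rceil$ stations at its depot.
This gives at most $16q^2n/K\leq4k/K$ stations.

Fix $u\in U$.
Consider any set of fences of the classes in the claim, each within $d_U$-distance $3r$ of $u$, and let $A$ be the set of their bundles.
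There are at most $8q^2|A|$ such fences, and $|A|\leq t$ by~\eqref{eq:few}.
The leaders of the vertices of $A^+$ have at least $8q^2|A^+|/K\geq8q^2|A|$ stations.
Each of these stations is within distance $2r_*(K^2+2K)$ in $G$ of the depot of some bundle in $A$, so its ball of radius $r$ contains all fences of that bundle.
By Hall's theorem, the hypothesis of Lemma~\ref{lem:stations} holds.
\end{proofclaim}

\begin{claim}\label{claim:parts}
With the temporary help of $o(t^2)$ cops, $\Oh(k/K)$ cops can hold the robber in a territory $U'\subseteq U$ while guarding from $U'$ the active classes of the bundles in all parts.
\end{claim}

\begin{proofclaim}
We first carry out a construction for each part separately, without moving any cops.
Start with $V=U$ and with an edgeless graph $\Gamma$ on the active classes of the part.
There are $K^2$ stages, indexed by $j=a,\dots,a+K^2-1$.
At the start of stage $j$, all fences of these classes are declared \emph{old} and unmarked.
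Suppose that some vertex of $V$ is within $d_V$-distance $3r_j$ of two unmarked old fences, which lie in distinct classes of the same bundle that are not adjacent in $\Gamma$.
Take a shortest path in $G[V]$ between the neighborhoods of the two fences, remove it from $V$, and add it as a \emph{new} fence to one of the two classes.
Mark the two old fences, and make the two classes adjacent in $\Gamma$.
The stage ends when no such step is possible.

By induction, the old fences of stage $j$ lie within distance $r_j$ of their depots.
So all added fences lie within distance $r_*$ of their depots, and those added for distinct parts are disjoint.
Extend each free terminal by the active classes attached to it, including their added fences, and by the connectors that attach them.
These extensions are disjoint and connected, and they use only vertices of $R_0$.
By \ref{t1} and~\ref{t2}, distinct edges of the graphs $\Gamma$ give distinct pairs of adjacent extensions, and each terminal is in at most $4q^2(t^{0.7}+1)\leq t$ such pairs.
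By sparsity, at most $Ct^2\leq Kk$ fences are added over all parts and all stages.
Therefore, there is $j$ such that at most $k/K$ fences are added in stage $j$, over all parts.
We end all the constructions after this stage $j$.

In one stage, a class gains at most one fence and at most one neighbor in $\Gamma$ for each of its old fences.
So every class has at most $4K\cdot2^{K^2}=D$ fences and at most $D$ neighbors.
Fix a part, its final set $V$, one of its bundles, and $v\in V$.
As stage $j$ has ended, the classes of this bundle with an unmarked old fence within $d_V$-distance $3r_j$ of $v$ form a clique in $\Gamma$.
Hence, there are at most $D(D+1)$ such fences.
By Lemma~\ref{lem:stations} with radius $r_j$, all unmarked old fences of the bundle can be guarded from $V$ by $\Oh(D^2)$ cops based at its depot.
Each marked or new fence of stage $j$ gets its own cop.
Over all parts, this takes $\Oh(D^2n)+3k/K=\Oh(k/K)$ cops.

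The cops now treat the parts one at a time.
For each part, they delete its added fences in the order of their construction.
Each is a fence for the territory at its turn, since this territory is contained in the set $V$ in which the path was chosen.
A part has at most $4q^2Dt^{1.5}=o(t^2)$ added fences.
After the deletions, the territory lies in the final set $V$ of the part.
So the guards from the previous paragraph can be set up, and the cops who made the deletions are free for the next part.
\end{proofclaim}

Every vertex that was removed from the territory during the phase, and is adjacent to the final territory, is now covered by one of the guards described above.
They use $\Oh(k/K)+o(t^2)=\Oh(k/K)$ cops in total.
Each guard works as long as the robber stays in a set that contains the final territory, so together they hold him there.
We release all the other cops of the phase.
At any moment, these numbered at most $2k+o(t^2)$.
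This completes the description of a phase, and the proof.
\end{proof}

\end{document}
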